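# The Baumslag–Gersten group has the largest Dehn function among one-relator groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dehn function of every one-relator group is bounded by a tower of twos of height $\log_2 n+O(1)$. The Baumslag–Gersten group attains this bound, so this proves a conjecture of Gersten. The best previous general bound was Ackermann's function. Along the way we prove the conjecture of Louder and Wilton that a one-relator group of primitivity rank two is hyperbolic relative to its two-generator peripheral subgroup.

## 1. Introduction

All one-relator groups here are finitely generated. Put $\operatorname{tow}(0)=1$ and $\operatorname{tow}(k+1)=2^{\operatorname{tow}(k)}$. Gersten [Ge1] showed that the Dehn function of
$$BG=\langle a,t\mid a^{a^t}=a^2\rangle$$
exceeds every iterated exponential, and Platonov [Pl] showed that it is $\simeq\operatorname{tow}(\lfloor\log_2 n\rfloor)$. Gersten conjectured that no one-relator group has a larger Dehn function. Gardam and Woodhouse [GW] recall this conjecture before showing that the exponents of polynomial Dehn functions of one-relator groups are dense in $[2,\infty)$.

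The best general upper bound has been Bernasconi's [Be], which is Ackermann's function. It was not even known whether some fixed level of the Ackermann hierarchy bounds all one-relator Dehn functions; see [Ge2] and [LN, §2.8].

**Theorem A.** *For every one-relator group $G$ there is a constant $C$ such that*
$$\delta_G(n)\le \operatorname{tow}(\lfloor\log_2 n\rfloor+C)\qquad(n\ge1).$$
*Hence $\delta_G\preceq\delta_{BG}$. A bound of the same form holds for the distortion of each Magnus subgroup and each cyclic subgroup.*

The proof needs a structure theorem. Let $G=F/\langle\!\langle r\rangle\!\rangle$, where $F$ is free and $r\ne1$ is not a proper power. Suppose $r$ is imprimitive in some rank-two subgroup of $F$. Louder and Wilton [LW] showed that there is then a largest such rank-two subgroup $W$, and that $P=W/\langle\!\langle r\rangle\!\rangle$ embeds in $G$. They conjectured that $G$ is hyperbolic relative to $P$. If there is no such subgroup, we put $W=\langle r\rangle$ and $P=1$.

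**Theorem B.** *The group $G$ is hyperbolic relative to $P$, and its Magnus subgroups are relatively quasiconvex.*

The case $P=1$ is due to Linton [L1], who also proved that Magnus subgroups of hyperbolic one-relator groups are quasiconvex [L2]. To my knowledge the case $P\neq1$ was open. A 2026 OpenAI preprint, which I know through [KM], announces that one-relator groups without Baumslag–Solitar subgroups are hyperbolic. We do not use it.

**Method.** The usual induction on the Magnus hierarchy loses a level of the Ackermann hierarchy at each step. We instead give a power $q^x$ a weight $\lambda(x)$ that doubles when $x$ is exponentiated. We show that weights are subadditive, with multiplicative constant exactly one, up to an error linear in the number of powers. This property passes to relatively hyperbolic groups (§3) and to suitable HNN extensions (§5). Theorem B lets us alternate these two steps.

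**Conventions.** Implied constants depend only on the groups and finite data under discussion. "Cyclic" includes trivial. Two infinite cyclic subgroups, or their generators, are *commensurable* if the subgroups intersect nontrivially. Stabilisers of segments in trees are pointwise stabilisers. For classical facts on one-relator groups see [LS].

## 2. Weights

Define an even function $\lambda$ by
$$\lambda=1\text{ on }[0,1],\qquad \lambda(x)=x\text{ on }[1,2],\qquad \lambda(2^x)=2\lambda(x)\text{ for }x\ge1.$$
It is continuous and nondecreasing on $[0,\infty)$, and $\lambda(\operatorname{tow}(k))=2^k$.

For almost all $y>2$ we have $\lambda'(y)=2\lambda'(\log_2y)/(y\ln2)$, so $\lambda$ is $\frac32$-Lipschitz. For $x\ge4$ it follows that $\lambda(x^2)=4\lambda(1+\log_2\log_2x)\le\lambda(x)+6$. The same inequality is immediate for $0\le x\le4$. Therefore
$$\lambda(x+y),\ \lambda(xy)\le\max\{\lambda(x),\lambda(y)\}+7,\qquad \lambda(C^{|x|})\le2\lambda(x)+O(1)$$
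for fixed $C\geq 1$. We use these rules without comment.

A *power word* over a finite set $\Sigma$ of words is a word $q_1^{x_1}\cdots q_n^{x_n}$ with $n\ge1$ and $q_i\in\Sigma$. Its *weight* is $\sum\lambda(x_i)$.

**Definition.** A torsion-free finitely presented group is *tame* if, for every finite $\Sigma$, the power words $w=q_1^{x_1}\cdots q_n^{x_n}$ over $\Sigma$ satisfy:

* **(T1)** If $w=q^y$ in the group, where $q\in\Sigma$ is nontrivial, then $\lambda(y)\le\sum\lambda(x_i)+O(n)$.
* **(T2)** If $w=1$ in the group, then $\lambda(\operatorname{Area}w)=O(\sum\lambda(x_i))$.

This does not depend on the finite presentation, and $\mathbb Z$ is tame. Taking all $x_i=1$ in (T2) gives $\lambda(\delta(n))=O(n)$, which is the bound in Theorem A.

## 3. Relatively hyperbolic groups

Let $H$ be torsion-free, finitely generated, and hyperbolic relative to a finite family $\mathcal P$ of nontrivial subgroups. We allow $\mathcal P=\emptyset$ and $\mathcal P=\{H\}$. Let $d$ be a word metric. Let $(\hat H,\hat d)$ be the Cayley graph obtained by adding the elements of the peripheral subgroups as generators.

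For a peripheral coset $Q=gP$, let $\pi_Q(x)$ be a $\hat d$-nearest point of $Q$ to $x$. A *$Q$-edge* is an edge with ends in $Q$ labelled by a letter from $P$. We use the following standard facts.

**(R1)** Geodesic triangles in $\hat H$ are uniformly slim, even with respect to $d$ [O1, Theorem 3.26]. Stabilisers of distinct peripheral cosets intersect trivially. A subgroup without loxodromic elements is parabolic. A loxodromic element lies in a unique maximal cyclic subgroup. This subgroup may be added to $\mathcal P$ [O2], and relatively quasiconvex subgroups remain so [Ya].

**(R2)** If a quasigeodesic edge path from $x$ to $y$ has no $Q$-edge, then $d(\pi_Qx,\pi_Qy)$ is bounded in terms of the quasigeodesic constants. This is [O3, Proposition 3.2] for a quadrilateral. In particular $\pi_Q$ is coarsely Lipschitz for $d$. A geodesic from $x$ to $y$ has at most one $Q$-edge, and its ends are within $d$-distance $O(1)$ of $\pi_Qx$ and $\pi_Qy$.

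**(R3)** A subgroup $K$ is *relatively quasiconvex* if geodesics of $\hat H$ between points of $K$ stay within bounded $d$-distance of $K$. Then $K$ is hyperbolic relative to its finitely many conjugacy classes of nontrivial maximal parabolic subgroups, and $\hat K\to\hat H$ is a quasi-isometric embedding [Hr]. Conversely, $K$ is relatively quasiconvex if it embeds quasi-isometrically in $\hat H$ for a generating set consisting of a finite set and finitely many parabolic subgroups [MW]. Undistorted subgroups, and intersections of two relatively quasiconvex subgroups, are relatively quasiconvex [Hr].

Call $K$ **good** if it is finitely generated, free and relatively quasiconvex, and its parabolic subgroups are cyclic. We fix a basis of each good subgroup and write $|\alpha|$ for length in that basis. Cyclic subgroups are good. By (R3), so are conjugates, pairwise intersections and finitely generated subgroups of good subgroups.

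A *side* is a pair $(g,g\alpha)$ with $\alpha$ in a good subgroup $K$. Its *group* at a peripheral coset $Q$ is $Z=\operatorname{Stab}(Q)\cap gKg^{-1}$. If $Z\ne1$, then $g^{-1}Zg$ is the stabiliser of a peripheral coset $Q'=k\langle z\rangle$ of $K$. We define the *exponent* $s$ of the side at $Q$ by
$$\pi_{Q'}(\alpha)=\pi_{Q'}(1)z^s,$$
with projections taken in $\hat K$. If $Z=1$ we put $s=0$.

**Lemma 3.1.** *We have $|s|=O(|\alpha|+1)$ and*
$$\pi_Q(g\alpha)=\pi_Q(g)\,u\,p^s\,u',$$
*where $u,u',p$ lie in a fixed finite subset of the peripheral subgroup. If $Z\ne1$, then $d(\pi_Q(g\alpha),g\pi_{Q'}(\alpha))=O(1)$, and $\pi_Q(g)u$ conjugates $\langle p\rangle$ to $Z$.*

*Proof.* The bound on $s$ follows from (R2) in $K$, since cyclic subgroups of $K$ are undistorted.

For each peripheral subgroup $\langle z\rangle=K\cap fPf^{-1}$ of $K$, put $p=f^{-1}zf$. Replace each letter $z^j$ by $f\cdot p^j\cdot f^{-1}$, spelling $f$ and the basis of $K$ in the finite generating set. After translation by $g$, this turns geodesics of $\hat K$ into uniform quasigeodesics of $\hat H$.

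If $Z=1$, these paths have no $Q$-edges, and (R2) applies. Otherwise their $Q$-edges come only from $Q'$-edges, and a shortest path from $\alpha$ to $Q'$ has none. So (R2) places $\pi_Q(g\alpha)$ within $O(1)$ of $g\pi_{Q'}(\alpha)f\in Q$. The same holds for $\alpha=1$. Define $u$ by $\pi_Q(g)u=g\pi_{Q'}(1)f$. ∎

**Proposition 3.2.** *Let $\beta=\alpha_1\cdots\alpha_n$, where $\beta$ and the $\alpha_i$ lie in members of a fixed finite family of good subgroups. Let $s_Q$ be the exponent of $(1,\beta)$ at $Q$.*

1. *$\lambda(|\beta|)\le\max_{i,Q}\{\lambda(|\alpha_i|),\lambda(s_Q)\}+O(n)$.*

*If the peripheral subgroups are tame, then also:*

2. *$\lambda(|\beta|)\le\sum\lambda(|\alpha_i|)+O(n)$.*
3. *If $\beta=1$, then $\lambda(\operatorname{Area}(\alpha_1\cdots\alpha_n))=O(\sum\lambda(|\alpha_i|))$.*

*In particular, $H$ is then tame.*

*Proof.* (1) By (R3), a geodesic for $\beta$ in $\hat K$ has $O(1+\sum|\alpha_i|)$ edges. By (R2) in $K$, each peripheral edge has label $z^j$ with $j=s_Q+O(1)$ for some $Q$.

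(2) Project the polygon to $Q$ using Lemma 3.1, and apply (T1) in the peripheral subgroup. This gives $\lambda(s_Q)\le\sum\lambda(|\alpha_i|)+O(n)$. Now use (1).

(3) Put $\Lambda=\sum\lambda(|\alpha_i|)\ge n$. The length $\ell$ of the loop satisfies $\lambda(\ell)=O(\Lambda)$. Join $1$ to every vertex of the loop by a geodesic of $\hat H$, and join corresponding vertices of consecutive geodesics by geodesics. This cuts the loop into $O(\ell^2)$ loops of length $O(1)$ in $\hat H$. Whenever two nonconsecutive vertices of a small loop lie in one peripheral coset, cut along the peripheral edge between them. There are still $O(\ell^2)$ loops.

By (R2), the projection to $Q$ of any vertex used is within $O(1)$ of the projection of a vertex of the original loop. By Lemma 3.1, the label of any $Q$-edge used is therefore represented by a power word of weight $O(\Lambda)$ over a fixed finite generating set of the peripheral subgroup. Spell each such label by a power word of least weight.

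If a small loop has at most one $Q$-edge for every $Q$, then all its edges have $d$-length $O(1)$ by (R2), so its area is $O(1)$. Otherwise it has at most three edges, and all its vertices lie in one coset $Q$. An edge that is not a $Q$-edge then has $d$-length $O(1)$, and can be respelled in the peripheral subgroup at bounded cost. So (T2) gives $\lambda(\operatorname{Area})=O(\Lambda)$ for each small loop. Multiplying the largest area by $O(\ell^2)$ proves (3). ∎

**Lemma 3.3.** *Let $K,L$ be relatively quasiconvex. There is a finite set $E\subset H$ such that, for every $h\in H$, the nearest-point projection of $hK$ to $L$ in $\hat H$ satisfies one of the following:*

* *it has $\hat d$-diameter $O(1)$;*
* *it lies within $\hat d$-distance $O(1)$ of $l(L\cap fKf^{-1})$, for some $l\in L$ and $f\in E$ with $hK=lfK$.*

*The second alternative holds whenever $L\cap hKh^{-1}$ contains a loxodromic element.*

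*Proof.* Suppose the diameter exceeds a large constant $4D$. Let $y$ be a projection of $x\in hK$. Choose a projection $y'$ of some $x'\in hK$ with $\hat d(y,y')\ge2D$, and take $z\in[y,y']$ at distance $D$ from $y$.

The point $z$ is $d$-close to $L$, and by (R1) it is $d$-close to another side of the quadrilateral $xyy'x'$. As $y,y'$ are nearest points and $D$ is large, that side is $[x,x']$. Thus $y$ is $\hat d$-close to some $l'\in L$ with $l'f'K=hK$, where $f'$ lies in a fixed finite set $E$.

Fix one such pair $(l,f)$. For each $f'\in E$, the elements $l''\in L$ with $l''f'K=fK$ form at most one right coset of $L\cap fKf^{-1}$, and this coset depends only on $f,f'$. Taking $l''=l^{-1}l'$ gives the second alternative. The last assertion holds because $L\cap hKh^{-1}$ preserves the set of all projections. ∎

## 4. HNN extensions over good subgroups

Keep $H$ as in §3. Let $\psi:A\to B$ be an isomorphism of good subgroups, matching their bases, and let
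$$G=\langle H,t\mid t\alpha t^{-1}=\psi(\alpha),\ \alpha\in A\rangle .$$
Let $S$ be the Bass–Serre tree. A vertex $v$ corresponds to a coset $Y_v$ of $H$, with a copy $\hat d_v$ of $\hat d$. The $t$-edges over an edge of $S$ join a coset of $B$ to a coset of $A$. We call these *edge cosets*.

The splitting is **$R$-cyclic** if segments of length $R$ have cyclic stabilisers. It is **type-preserving** if $\psi$ maps the parabolic elements of $A$ onto those of $B$.

A *flag* is a pair $(e,Z)$, where $e$ is an edge and $Z\neq1$ is a maximal cyclic subgroup of $G_e$. It is *long* if a nontrivial element of $Z$ fixes a segment of length $R$ ending with $e$.

**Lemma 4.1.** *Suppose the splitting is $R$-cyclic.*

1. *There are finitely many $G$-orbits of long flags.*
2. *The splitting can be made type-preserving by adding finitely many cyclic subgroups to $\mathcal P$, each of which meets a $G$-conjugate of an original member nontrivially.*

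*Proof.* (1) We claim that for each $n$ there are finitely many orbits of pairs $(e,J)$, with $J\le G_e$ finitely generated, such that every nontrivial stabiliser of an $n$-segment ending with $e$ has finite index in such a $J$.

For $n=1$ take $J=G_e$. To extend across a vertex to an edge $e'$, replace $J$ by $J\cap G_{e'}$. If this group contains an element loxodromic at that vertex, Lemma 3.3 leaves finitely many possibilities up to the action of $G$. If it is nontrivial and parabolic, it has finite index in a maximal parabolic subgroup of $G_{e'}$, and these form finitely many orbits. This proves the claim. For $n=R$ the relevant groups $J$ are cyclic, and (1) follows.

(2) Call a flag $(e,Z)$ *marked* if $Z$ meets a $G$-conjugate of a member of $\mathcal P$ nontrivially. Then some $1\neq z\in Z$ fixes a segment ending with $e$ and is parabolic at its initial vertex. If the segment has length at least $R$, the flag is long.

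Otherwise the flag is reached in fewer than $R$ steps from a flag that is parabolic at an endpoint. Each step passes to a commensurable flag on an adjacent edge. There are finitely many orbits of flags parabolic at an endpoint. By this fact and Lemma 3.3 with $K$ cyclic, each step has finitely many outcomes up to $G$. So there are finitely many orbits of marked flags.

Whenever a marked flag is loxodromic at an endpoint, add the conjugacy class of the maximal cyclic subgroup containing it. Afterwards a flag is parabolic at either endpoint exactly when it is marked. ∎

Suppose now that the splitting is type-preserving. We use peripheral structures and projections on $A$ and $B$ that correspond under $\psi$.

Define a graph $\Theta$ whose vertices are the peripheral cosets in all the $Y_v$. For each edge $e=vv'$ of $S$ and each nontrivial maximal parabolic subgroup $Z\le G_e$, join the peripheral cosets in $Y_v$ and $Y_{v'}$ stabilised by $Z$. The group $G$ acts cocompactly on $\Theta$, with infinite cyclic edge stabilisers.

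The map $\Theta\to S$ is locally injective, because $Z=G_e\cap\operatorname{Stab}(Q)$. We therefore identify a component $\theta$ with a subtree of $S$, and write $Q_v$ and $Z_e$ for its cosets and edge groups. An edge $e$ at $v\in\theta$ belongs to $\theta$ exactly when $G_e\cap\operatorname{Stab}(Q_v)\ne1$. Consequently:

**(4.1)** If $z\ne1$ stabilises some $Q_v$, then its fixed tree lies in $\theta$, and $z$ stabilises $Q_w$ for every vertex $w$ that it fixes.

The next result is an acylindrical combination theorem in the tradition of [BF, Da]. We include a proof because our edge groups need not be fully quasiconvex.

**Proposition 4.2.** *Suppose the splitting is type-preserving and segments of length $R$ have trivial stabilisers. Let $\hat G$ be the Cayley graph of $G$ for $t$ and the generators of $\hat H$.*

1. *$\hat G$ is hyperbolic.*
2. *Let $K\le G$ be finitely generated, with each $K_v=K\cap G_v$ relatively quasiconvex in $G_v$. Then $K$ embeds quasi-isometrically in $\hat G$, for a generating set consisting of a finite set and finitely many parabolic subgroups of the groups $K_v$.*

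*Proof.* For adjacent $v,v'$, define a map $Y_v\to Y_{v'}$ by projecting to the edge coset and then crossing the $t$-edge. These maps are uniformly coarsely Lipschitz, since crossing is a quasi-isometry of edge cosets by (R3). For $x\in Y_{v(x)}$, let $x_v\in Y_v$ be its image under the composite along $[v(x),v]$.

By Lemma 3.3 and induction on $n$, the image of the composite along an $n$-segment lies near a coset $gJ$ such that $gJg^{-1}$ fixes the segment. Here $J$ belongs to a finite family of good subgroups, and the family and the constants depend only on $n$. For $n=R$ we get:

**(4.2)** Composites along segments of length $R$ have images of diameter $O(1)$.

(1) Let $\mathcal L(x,y)$ be the union of geodesics $[x_v,y_v]\subset Y_v$ over $v\in[v(x),v(y)]$. If $v'$ follows $v$, then $y_v$ lies in the edge coset towards $v'$. So $[x_v,y_v]$ passes near the projection of $x_v$ to that coset, which is adjacent to $x_{v'}$. Thus a uniform neighbourhood of $\mathcal L(x,y)$ is connected. It has bounded diameter when $x,y$ are adjacent. By the criterion in [Bo, Proposition 3.1], it suffices to show that $\mathcal L(x,y)$ lies uniformly near $\mathcal L(x,z)\cup\mathcal L(z,y)$.

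Let $m$ be the median of $v(x),v(y),v(z)$. By symmetry, consider $v\in[v(x),m]$. The geodesic $[x_v,y_v]$ lies near $[x_v,z_v]\cup[z_v,y_v]$, and $[x_v,z_v]\subset\mathcal L(x,z)$. If $v$ is at distance at least $R$ from $m$, then $[z_v,y_v]$ is short by (4.2).

Otherwise apply the following standard fact fewer than $R$ times: the geodesic between the projections of two points to a quasiconvex set is short, or lies near the geodesic between the points. Together with stability of quasigeodesics, it shows that $[z_v,y_v]$ is short or lies near $[z_m,y_m]\subset\mathcal L(z,y)$. This proves (1).

(2) We first show that
$$\sum_{v\in[v(x),v(y)]}\bigl(1+\hat d_v(x_v,y_v)\bigr)=O\bigl(1+d_{\hat G}(x,y)\bigr).\tag{4.3}$$
Let $z$ move along a geodesic from $x$ to $y$. The point $z_v$ moves by $O(1)$ at each step. By (4.2), it moves by $O(1)$ in total along any subpath lying over the complement of the $R$-ball about $v$. So the summand for $v$ is $O(1+n_v)$, where $n_v$ counts the edges with an end over that ball. Each edge is counted for $O(R)$ vertices of $[v(x),v(y)]$, which proves (4.3).

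The subtree $S_K$ spanned by $Kv(1)$ is $K$-cocompact. Choose finitely many $K$-orbits of $t$-edges covering the edges of $S_K$. Let $\mathcal O$ be the union of $K$ with their endpoints, and put $\mathcal O_v=\mathcal O\cap Y_v$. This is a finite union of $K_v$-orbits.

Let $e$ be an edge of $S_K$ at $v$. By Lemma 3.3, the projection of $\mathcal O_v$ to the edge coset of $e$ lies near finitely many $(K\cap G_e)$-orbits, hence near the ends of the chosen $t$-edges. The bound is uniform by cocompactness. It follows that $x_v$ is uniformly near $\mathcal O_v$ for $x\in K$ and $v\in S_K$. Indeed, if $v$ is within $R$ of $v(x)$, iterate. Otherwise use (4.2) to replace $x$ by a point of $\mathcal O$ over the vertex $R$ steps before $v$.

Now let $x,y\in K$. Over each edge $vv'$ of $[v(x),v(y)]$, take a chosen $t$-edge starting near the projection of $x_v$. It ends near $x_{v'}$. This gives a sequence of points of $\mathcal O$ from $x$ to $y$ whose step inside $Y_v$ has length $O(1+\hat d_v(x_v,y_v))$.

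Generate $K$ by a finite set and representatives of the finitely many $K$-conjugacy classes of maximal parabolic subgroups of the $K_v$, $v\in S_K$. Map the sequence to $K$ by an equivariant retraction $\mathcal O\to K$. By (R3) for the groups $K_v$, its total length is at most a constant times the left side of (4.3). This gives the required upper bound on distance in $K$. The opposite inequality is immediate. ∎

## 5. Tameness of HNN extensions

**Proposition 5.1.** *Let $G$ be as in §4, and suppose the members of $\mathcal P$ are tame. Assume one of the following.*

* **(C)** *The splitting is $R$-cyclic for some $R$.*
* **(E)** *In each $P\in\mathcal P$, the nontrivial elements that are $H$-conjugate into $A$ or $B$ are pairwise commensurable.*

*Then $G$ is tame.*

*Proof.* We may assume that each word of $\Sigma$ is either *elliptic* (a word in $H$) or *hyperbolic* (cyclically Britton-reduced and involving $t$). Indeed, conjugating into this form adds $O(n)$ syllables of exponent one, at an area cost linear in the length.

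Let $w=q_1^{x_1}\cdots q_n^{x_n}$ with all $x_i\ne0$. If $w=q^y$ with $q$ hyperbolic, then $|y|=O(\sum|x_i|)$ and (T1) holds. So suppose $w=q^y$ with $q$ elliptic, allowing $q=1$ for (T2). Regard $w$ as a path starting at $1$.

**Step 0: the tree of cancellations.** Britton reduction matches the $t$-letters of $w$ in nested pairs, which we call *arcs*. An arc $c$ lies over an edge $e(c)$ of $S$. The word strictly inside it represents an element $\gamma_c$ of $A$ or $B$. Its ends lie in distinct hyperbolic syllables $i<j$. Put $I(c)=[i,j]$ and $\nu(c)=j-i$.

Add a root $*$ enclosing all of $w$, with $\gamma_*=q^y\in\langle q\rangle$ and $I(*)=[0,n+1]$. Here $0$ and $n+1$ are empty elliptic syllables. A *node* is an arc or the root.

Let $c$ have children $c_1,\dots,c_m$, and put $m'=\nu(c)-\sum\nu(c_\mu)\ge0$. Reducing the children gives a polygon $\Delta_c$ in one vertex space. It has $O(m+m')$ sides:

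* one labelled $\gamma_c$;
* one labelled $\psi^{\pm1}(\gamma_{c_\mu})$ for each child;
* whole elliptic syllables, which we call *free* at $c$;
* pieces of hyperbolic syllables, of bounded length.

All sides come from a fixed finite family of good subgroups. Two children share at most one syllable, and then they are consecutive.

Call $c$ *thin* if $m=1$ and $m'=0$. Descending from $c$, let $\bar c$ be the first node that is not thin, possibly $c$ itself. Then $I(\bar c)=I(c)$, and the descent has $O(\min\{|x_i|,|x_j|\})$ steps.

Suppose a function $\varepsilon\ge0$ on nodes satisfies
$$\varepsilon(c)\le\sum_\mu\varepsilon(c_\mu)+O(m+m'),\tag{5.1}$$
where $c_\mu,m,m'$ refer to $\bar c$. Then $\varepsilon(c)=O(\nu(c))$. This follows by induction, because at a node that is not thin
$$(2\nu(c)-1)-\sum_\mu(2\nu(c_\mu)-1)=2m'+m-1\ge\tfrac12(m+m').$$

**Step 1: proof of (T2).** At a thin arc, the polygon is an equation $\gamma=h\gamma'h'$ with $\gamma\in K$ and $\gamma'\in K'$. There are finitely many possibilities for $K,K',h,h'$. Two solutions differ by an element of $K\cap hK'h^{-1}$. This group is finitely generated, hence undistorted in both free groups. So $|\gamma|+1\le C(|\gamma'|+1)$. Iterating from $\bar c$ to $c$ gives
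$$\lambda(|\gamma_c|)\le\max\{\lambda(|\gamma_{\bar c}|),\ \lambda(x_i)+\lambda(x_j)\}+O(1).\tag{5.2}$$

By (5.2) and Proposition 3.2(2) for $\Delta_{\bar c}$, the positive part of
$$\lambda(|\gamma_c|)-\sum_{k=i}^{j-1}\bigl(\lambda(x_k)+\lambda(x_{k+1})\bigr)$$
satisfies (5.1). Hence $\lambda(|\gamma_c|)=O(\sum_{k\in I(c)}\lambda(x_k))$.

Let $\Lambda$ be the weight of $w$. The sides of each $\Delta_c$ now have total weight $O(\Lambda)$, so $\lambda(\operatorname{Area}\Delta_c)=O(\Lambda)$ by Proposition 3.2(3). If $w=1$, these polygons and one corridor of area $|\gamma_c|$ for each arc fill $w$. The number of arcs is at most the length of $w$. This proves (T2).

This argument counts some syllables twice. To obtain (T1) we must count each only once.

**Step 2: merging sides.** Suppose some hyperbolic syllables have been declared *straight*. Put $\omega_k=\lambda(x_k)$ if syllable $k$ is elliptic or straight, and $\omega_k=0$ otherwise. Let $\Omega(c)=\sum_{k\in I(c)}\omega_k$.

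Fix a node $c$ and a peripheral coset $Q$ in the vertex space of $\Delta_c$. Let $s$ be the exponent at $Q$ of the side $\gamma_c$. Let $s_\mu$ and $Z_\mu$ be the exponents and groups of the children's sides. Assume:

**(∗)** If two children share a straight syllable and both their groups are nontrivial, then these groups are commensurable.

We claim that
$$\lambda(s)-\Omega(c)\le\sum_\mu\bigl(\lambda(s_\mu)-\Omega(c_\mu)\bigr)^++O(m+m').\tag{5.3}$$

We may assume $s\ne0$. Project $\Delta_c$ to $Q$ by Lemma 3.1. Children with $Z_\mu=1$ contribute bounded factors. Divide the others into maximal *runs*, in which consecutive children share a straight syllable.

Two consecutive members of a run contribute a subword $p^{x}u\,\tilde p^{x'}$, with finitely many possibilities for $p,u,\tilde p$. By (∗), $p^au=u\tilde p^{b}$ for bounded nonzero integers $a,b$. Dividing $x$ by $a$ gives
$$p^{x}u\,\tilde p^{x'}=p^{\rho}u\,\tilde p^{x''},\qquad|\rho|<|a|,\qquad\lambda(x'')\le\max\{\lambda(x),\lambda(x')\}+O(1).$$
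So each run merges into bounded factors and a single power. The weight of that power is at most the largest $\lambda(s_\mu)$ in the run, plus $O(1)$ for each member.

Choose a child attaining this maximum in each run. By (T1) in the peripheral subgroup,
$$\lambda(s)\le\sum_{\mu\text{ chosen}}\lambda(s_\mu)+\sum_{k\text{ free}}\lambda(x_k)+O(m+m').$$
Distinct chosen children share only syllables with $\omega_k=0$. Therefore $\sum_{\text{chosen}}\Omega(c_\mu)+\sum_{\text{free}}\omega_k\le\Omega(c)$, and (5.3) follows.

**Step 3: (T1) under (E).** Declare every hyperbolic syllable straight. Then (∗) holds for every $Q$. Put $\varepsilon(c)=(\lambda(|\gamma_c|)-\Omega(c))^+$.

Apply (5.3) at $\bar c$ for all $Q$, using $\lambda(s_\mu)\le\lambda(|\gamma_{c_\mu}|)+O(1)$. Then apply Proposition 3.2(1) and (5.2). This shows that $\varepsilon$ satisfies (5.1). At the root we obtain (T1).

**Step 4: (T1) under (C).** By (R1) and Lemma 4.1, we may add cyclic subgroups to $\mathcal P$ so that $q$ is parabolic and the splitting is type-preserving. Let $\theta$ be the component of $\Theta$ containing the peripheral coset of $H$ stabilised by $q$.

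If $e(c)\in\theta$, let $s(c)$ be the exponent of the side belonging to $c$, at the coset $Q_v$ over either end of $e(c)$. The two ends give the same number. Put $s(c)=0$ for other arcs, and $s(*)=y$.

A hyperbolic syllable runs along the axis in $S$ of a conjugate $g$ of $q_k$. Declare it straight if this axis lies in $\theta$ and all its groups $Z_e$ are commensurable. Then (∗) holds at the cosets $Q_v$.

Let $\tau$ be the translation length of $g$. We claim:

**(5.4)** If $R+\tau$ consecutive edges of the axis lie in $\theta$ and have commensurable groups $Z_e$, then the syllable is straight.

Choose $z\ne1$ in all these groups. Both $z$ and $gzg^{-1}$ fix a common segment of length $R$, so they are commensurable by (C). Hence all $g^kzg^{-k}$ are commensurable with $z$. Every edge of the axis is therefore fixed by a nontrivial power of $z$, and (4.1) proves the claim.

Let $c$ be thin, with child $c_1$ and $e(c)\in\theta$. Projection gives an equation
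$$p^{s(c)}=u\,\tilde p^{s(c_1)}u',$$
with finitely many possibilities for $p,\tilde p,u,u'$. Comparing with a fixed solution gives $|s(c)|+1\le C(|s(c_1)|+1)$. Moreover $s(c)=O(1)$ unless $e(c_1)\in\theta$ and $Z_{e(c)},Z_{e(c_1)}$ are commensurable, because otherwise the equation determines $s(c)$.

The arcs from $\bar c$ to $c$ lie over consecutive edges of the axes of both syllables $i$ and $j$. If both syllables are straight, we iterate as in (5.2). If either is not straight, then by (5.4) the exponent returns to $O(1)$ at bounded intervals, so $|s(c)|=O(|s(\bar c)|+1)$. In both cases
$$\lambda(s(c))\le\max\{\lambda(s(\bar c)),\ \omega_i+\omega_j\}+O(1).$$
Together with (5.3), this shows that $(\lambda(s(c))-\Omega(c))^+$ satisfies (5.1). At the root we obtain (T1). ∎

## 6. Proof of Theorem B

Let $G=F/\langle\!\langle r\rangle\!\rangle$, $W$ and $P$ be as in §1, and let $X$ be the presentation complex, which is aspherical. We use the following results of Louder and Wilton [LW, §1 and §6.3].

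* Every two-generator subgroup of $G$ is free or conjugate into $P$. If $P\neq1$, then $P$ is not cyclic.
* Let $Y\to X$ be an immersion of a finite connected complex with no free faces, no vertices of valence one, and $\chi(Y)\ge0$. Then $\pi_1Y$ is free or its image is conjugate into $P$.

### 6.1. First $L^2$-Betti numbers

Let $\mathcal D=\mathcal D(G)$ be the Linnell division ring of the locally indicable group $G$ [JLA]. For $L\le G$ write $H_1(L)=H_1(L;\mathcal D)$. Its dimension $b(L)$ is the first $L^2$-Betti number of $L$. We use these standard properties [Lü].

* A free group of rank $k$ has $b=\max(k-1,0)$, and $b(P)=0$.
* Passing to a subgroup of finite index multiplies $b$ by the index.
* $H_0(L;\mathcal D)=0$ for $L\ne1$. By Mayer–Vietoris, $b$ is additive over finite graphs of groups with infinite cyclic edge groups, and a nontrivial free product has $b\ge1$.

**Lemma 6.1.** *A finitely generated noncyclic subgroup $L\le G$ with $b(L)=0$ is conjugate into $P$.*

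*Proof.* One-relator groups are coherent [JL], so $L$ is finitely presented. Realise the inclusion $L\to G$ by a combinatorial map of a finite complex to $X$, and fold. This gives an immersion $Y\to X$ and a factorisation $L\twoheadrightarrow\pi_1Y\to G$ of the inclusion. So $\pi_1Y=L$.

Collapse free faces and remove leaves. We have $\chi(Y)=b_2^{(2)}(\tilde Y)-b(L)\ge0$, and $L$ is not free. The second result of [LW] applies. ∎

The next lemma is an $L^2$ form of the strong inertia of Magnus subgroups [L1]. The method is that of [AJ].

**Lemma 6.2.** *Let $M$ be a Magnus subgroup of $G$, and let $L\le G$. The map*
$$\bigoplus_{LgM}H_1(L\cap gMg^{-1})\to H_1(L)$$
*is injective. In particular, $\sum_{LgM} b(L\cap gMg^{-1})\le b(L)$.*

*Proof.* Let $\Phi\subset\tilde X$ be the forest consisting of all vertices and the edges labelled by generators of $M$. The map in question is induced by $\Phi\subset\tilde X$ on $L$-equivariant homology. It suffices to show that $H_2^L(\tilde X,\Phi;\mathcal D(L))=0$, and then extend scalars to $\mathcal D$.

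Let $a$ be a generator that occurs in the cyclically reduced relator but not in $M$. One coordinate of the relative boundary map is right multiplication by $\partial r/\partial a$ on $\mathcal D(L)\otimes_{\mathbb ZL}\mathbb ZG$. This module embeds in $\mathcal D$, since coset representatives are linearly independent over $\mathcal D(L)$. Also $\partial r/\partial a\ne0$ in $\mathbb ZG$, because the boundary of a 2-cell embeds in $\tilde X$ by Weinbaum's theorem. So the boundary map is injective. ∎

Call a subgroup *Howson* if its intersection with every finitely generated subgroup is finitely generated. By Lemma 6.2, Magnus subgroups are Howson, and their conjugates meet any subgroup with $b=0$ in a cyclic group.

### 6.2. The Magnus splitting

Let $\|r\|_F$ be the least length of $r$ in a basis of $F$. If $r\in F'\le F$, then $\|r\|_{F'}\le\|r\|_F$, as one sees by collapsing a maximal tree in the covering graph. The inequality is strict if $F'\ne F$ and $r$ lies in no proper free factor of $F$. Indeed, the lift of $r$ then crosses an edge with distinct ends, which we can include in the tree.

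Suppose $r$ lies in no proper free factor, and let $\phi:F\twoheadrightarrow\mathbb Z$ kill $r$. Choose a basis $t,y_1,\dots,y_m$ with $\phi(t)=1$ and $\phi(y_i)=0$. After conjugation, $r$ is a cyclically reduced word in the basis $y_{i,j}=t^jy_it^{-j}$ of $\ker\phi$. Let $F'$ be generated by those $y_{i,j}$ for which $j$ lies between the least and greatest values occurring for $y_i$.

The Magnus–Moldavanskii splitting expresses $G$ as an HNN extension of $H=F'/\langle\!\langle r\rangle\!\rangle$. The associated subgroups $A,B$ are Magnus subgroups of $H$, and $\psi(y_{i,j})=y_{i,j+1}$. We have $\|r\|_{F'}<\|r\|_F$. The map $\phi$ defines a height function on $S$.

If $\phi(W)=0$, then $W\cap F'$ is a free factor of $W$ containing $r$, so it equals $W$. In that case $H$ has the same subgroups $W$ and $P$ as $G$.

**Lemma 6.3.** *Suppose $\phi(W)=0$, and $H$ is relatively hyperbolic with $A,B$ good. Then all sufficiently long segments of $S$ have trivial stabilisers.*

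*Proof.* We first show that the splitting is $R$-cyclic for some $R$, by counting ranks as in [L1]. Call a segment *large* if its stabiliser is noncyclic.

Apply Lemma 6.2 in a vertex group with $L=G_e$. The edge $e$ itself contributes all of $b(G_e)$. So distinct edges at a vertex that both ascend, or both descend, have cyclic common stabiliser. Hence large segments are monotone in height.

Let $N_n$ be the number of orbits of large $n$-segments $\sigma$, and let $\beta_n\ge N_n$ be the sum of $b(G_\sigma)$ over these orbits. By Lemma 6.2, the one-edge upward extensions of $\sigma$ contribute at most $b(G_\sigma)$ to $\beta_{n+1}$. The same holds for downward extensions. So $\beta_n$ is nonincreasing. Suppose its eventual value is positive.

Once $\beta_n$ is constant, every large $n$-segment extends. Then $N_n$ is nondecreasing and bounded, hence constant for $n\geq n_0$, say. Each large segment of length at least $n_0$ now has exactly one orbit of large extensions at each end, with the same value of $b$. By Lemma 6.2, an inclusion of such segments induces an isomorphism on $H_1$ of their stabilisers.

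A sufficiently long large segment contains distinct subsegments $\sigma$ and $g\sigma$ of length $n_0$. Here $\phi(g)\ne0$. Put $J_i=g^iG_\sigma g^{-i}$ and $N=\langle J_i:i\in\mathbb Z\rangle\le\ker\phi$. Consecutive $J_i$ intersect nontrivially, so by Mayer–Vietoris the images of the $H_1(J_i)$ span $H_1(N)$. By the isomorphisms above, these images coincide. So $b(N)<\infty$.

The group $L=\langle G_\sigma,g\rangle=N\rtimes\langle g\rangle$ is finitely generated. For all $k\ge1$,
$$k\,b(L)=b(\langle N,g^k\rangle)\le b(N)+1.$$
Thus $b(L)=0$, and Lemma 6.1 conjugates $L$ into $P$. This contradicts $\phi(g)\ne0$. So the splitting is $R$-cyclic.

Now suppose $z\ne1$ fixes a very long segment. By Lemma 4.1(1), the segment carries distinct flags $(e,Z)$ and $(ge,gZg^{-1})$, both containing $z$, with $e$ and $ge$ oriented in the same direction along it. Then $g$ is hyperbolic on $S$ and commensurates the elliptic subgroup $Z$. So $\langle Z,g\rangle$ is a two-generator group that is neither free nor conjugate into $P\le H$. This contradicts [LW]. ∎

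### 6.3. The induction

We prove that $G$ is hyperbolic relative to $P$ and that all its Howson subgroups are relatively quasiconvex. By Lemma 6.2, this implies that **Magnus subgroups are good**. We induct lexicographically on $(\|r\|_F,\operatorname{rk}F)$.

If $F=W$ there is nothing to prove. If $r$ lies in a proper free factor, write $F=F'*\langle t\rangle$ with $r\in F'$, and take $A=B=1$. As above, $W\le F'$. In the remaining case $\operatorname{rk}F\ge3$, so some $\phi:F\twoheadrightarrow\mathbb Z$ kills $W$. Take the corresponding Magnus splitting.

In both cases induction applies to $H$, with the same $P$. Long segments have trivial stabilisers, either because $A=B=1$ or by Lemma 6.3. If $P=1$, Proposition 4.2 with $\mathcal P=\emptyset$ shows that $G$ is hyperbolic.

Suppose $P\ne1$. Enlarge $\{P\}$ to a type-preserving family $\mathcal P$ by Lemma 4.1. Let $\theta$ be the component of $\Theta$ containing the coset $P$, and let $\Pi$ be its stabiliser. It is the fundamental group of a finite graph of groups with infinite cyclic edge groups, and with vertex groups cyclic or conjugate to $P$. So $\Pi$ is finitely generated and $b(\Pi)=0$.

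By Lemma 6.1, $P\le\Pi\le gPg^{-1}$ for some $g$. The noncyclic group $P$ fixes no edge of $S$, so $g\in H$. Malnormality in $H$ gives $g\in P$. Hence $\Pi=P$.

By (4.1) and Lemma 4.1(2), every member of $\mathcal P$ stabilises a vertex of a translate of $\theta$. It therefore lies in a $G$-conjugate of $P$. So $\hat G$ is quasi-isometric to the Cayley graph $\Gamma$ of $G$ for a finite set together with $P$. By Proposition 4.2, $\Gamma$ is hyperbolic.

By [DGO, Proposition 4.28], relative hyperbolicity follows once we check local finiteness. This means that only finitely many elements of $P$ are joined to $1$ by paths of bounded length in $\Gamma$ that avoid the peripheral edges of the coset $P$.

We use a retraction modelled on Mitra's [Mi]. Put $\rho(x)=\pi_{Q_v}(x_v)$, where $v$ is the vertex of $\theta$ nearest to $v(x)$. Then $\rho$ is the identity on $P$. It sends the ends of each permitted edge to points at bounded distance in the word metric of $G$:

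* For an edge inside $Y_v$ with $v\in\theta$, use (R2). It is not a $Q_v$-edge, because $\Pi=P$ means that $P$ is the only coset of $P$ in $\theta$.
* For a $t$-edge over $\theta$, apply Lemma 3.1 at both ends.
* For any other edge, both ends are sent into the projection to $Q_v$ of one edge coset whose group at $Q_v$ is trivial. This projection is bounded by Lemma 3.1.

Local finiteness follows, so $G$ is hyperbolic relative to $P$.

Finally, with $P$ trivial or not, let $K\le G$ be Howson. Each $K\cap G_v$ is Howson in $G_v$. It is relatively quasiconvex by induction and (R1). Proposition 4.2(2) and (R3) show that $K$ is relatively quasiconvex in $G$. This proves Theorem B. ∎

## 7. Proof of Theorem A

For a two-generator group, the Magnus splitting has
$$H=\langle a_0,\dots,a_k\mid r\rangle,\qquad A=\langle a_0,\dots,a_{k-1}\rangle,\qquad B=\langle a_1,\dots,a_k\rangle.$$
Here $k\ge1$, and $r$ involves both $a_0$ and $a_k$. Put $D=\langle a_1,\dots,a_{k-1}\rangle$. We use two results on Magnus subgroups.

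* **Collins** [Co]. If $M,M'$ are Magnus subgroups of $H$, possibly equal, then $M\cap hM'h^{-1}$ is cyclic unless $h\in MM'$.
* **Howie** [Ho]; see also [EH, Proposition 4.1]. If $A\cap B\ne D$, then in the free group a conjugate of $r$ lies in $\langle x,y\rangle$ or in $\langle xy,z\rangle$, for some words $x\in A$, $y\in B$ and $1\ne z\in D$.

**Lemma 7.1.** *If $A\cap B=D$, the splitting is $(k+1)$-cyclic.*

*Proof.* Consider a segment with noncyclic stabiliser. By Collins's theorem it is monotone, and at each interior vertex its two edge cosets intersect. A nontrivial element of the stabiliser determines a cyclic word in $A$ at each edge. At an interior vertex, the words read in $A$ and $B$ are the same cyclic word in $D$. Since $\psi$ shifts subscripts, the least subscript changes by one, always in the same direction, from each edge to the next. So the segment has at most $k$ edges. ∎

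The next lemma is closely related to Linton's analysis of exceptional intersections [L2].

**Lemma 7.2.** *Suppose $A\cap B\ne D$. Let $L\le H$ be finitely generated with $b(L)=0$. Then the nontrivial elements of $L$ that are conjugate into $A$ or $B$ are pairwise commensurable.*

*Proof.* Let $J\le H$, and let $U\subset J$ be invariant under conjugation in $J$. Call $(J,U)$ *aligned* if the nontrivial elements of $L\cap U$ are pairwise commensurable whenever $L\le J$ is finitely generated with $b(L)=0$. If $J$ is free, this holds for every $U$.

*Gluing principle.* Suppose $J$ acts on a tree without inversions, with edge stabilisers that are $H$-conjugate into $A$ or $B$. Suppose $U$ consists of elliptic elements and contains the edge stabilisers. If every $(J_v,U\cap J_v)$ is aligned, then $(J,U)$ is aligned.

To see this, we may assume that $L$ is noncyclic and fixes no vertex. Consider its minimal subtree. The edge stabilisers are cyclic by Lemma 6.2. They are nontrivial because $L$ is freely indecomposable. So the vertex stabilisers are finitely generated, and they have $b=0$ by additivity. Each nontrivial element of $L\cap U$ fixes a vertex of this subtree, and is commensurable with all the adjacent edge stabilisers. Connectedness finishes the proof of the principle.

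Take $x,y$ from Howie's theorem. Neither lies in $D$, because $r$ involves $a_0$ and $a_k$. As $D$ is a free factor of $A$ and of $B$, we have
$$A_0:=\langle D,x\rangle=D*\langle x\rangle,\qquad B_0:=\langle D,y\rangle=D*\langle y\rangle.$$
By the Freiheitssatz,
$$H=A*_{A_0}V*_{B_0}B,\qquad V=(D*\langle x\rangle*\langle y\rangle)/\langle\!\langle r\rangle\!\rangle.$$
Thus $A_0\cap B_0=A\cap B\ne D$. By the gluing principle, it suffices to show that $V$ is aligned for the $V$-conjugates of $A_0\cup B_0$.

*Case 1: $r\in\langle x,y\rangle$.* Then $V=D*P_0$ with $P_0=\langle x,y\mid r\rangle$. Since $A_0\cap B_0\ne D$, normal forms give a nontrivial element $x^a=y^{a'}$, which is central in $P_0$.

A noncyclic $L\le V$ with $b(L)=0$ is conjugate into $P_0$ by Kurosh's theorem. Retracting $V$ onto $P_0$ shows that an element of $P_0$ conjugate into $A_0$ or $B_0$ is $P_0$-conjugate to a power of $x$ or $y$. If nontrivial, it is commensurable with the central element $x^a$.

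*Case 2: $r\in\langle s,z\rangle$, where $s=xy$.* Then
$$V=V_0*\langle x\rangle=V_0*\langle y\rangle,\qquad V_0=D*_{\langle z\rangle}P_0,\qquad P_0=\langle s,z\mid r\rangle.$$

Take a reduced word in $D*\langle y\rangle$ representing an element of $A_0\setminus D$, and substitute $y=x^{-1}s$. The result is in normal form in $V_0*\langle x\rangle$, so all its $V_0$-entries lie in $D$. Some entry has the form $sd$ or $ds^{-1}$ with $d\in D$, or $sds^{-1}$ with $1\neq d\in D$. Hence $sDs^{-1}\cap D\ne1$. In the amalgam $V_0$ this forces $s\langle z\rangle s^{-1}\cap\langle z\rangle\ne1$. So $P_0$ commensurates $\langle z\rangle$.

By the gluing principle, $V_0$ is aligned for the conjugates of $D$. A noncyclic $L\le V$ with $b(L)=0$ is conjugate into $V_0$. The retractions $V\to V_0$ killing $x$ or $y$ show that an element of $V_0$ conjugate into $A_0$ or $B_0$ is $V_0$-conjugate into $D$. So $V$ is aligned. ∎

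**Theorem 7.3.** *Every torsion-free one-relator group is tame.*

*Proof.* Free groups are tame by Proposition 3.2, so assume $r\ne1$ and induct on $\|r\|_F$. By Theorem B and Proposition 3.2, it suffices to show that $P$ is tame when $P\ne1$. Since $\|r\|_W\le\|r\|_F$, we may assume that $F=W$ has rank two. Then $r$ lies in no proper free factor, and some $\phi:F\twoheadrightarrow\mathbb Z$ kills $r$.

Take the Magnus splitting, with vertex group $H$. By §6.3, $H$ is hyperbolic relative to its own subgroup $P_H$, and $A,B$ are good. The group $P_H$ is trivial or has a shorter relator, so it is tame by induction. Also $b(P_H)=0$.

If $A\cap B=D$, Lemma 7.1 gives hypothesis (C). Otherwise Lemma 7.2 gives hypothesis (E). In either case Proposition 5.1 shows that $G$ is tame. ∎

*Proof of Theorem A.* If $G$ has torsion, Newman's spelling theorem shows that $G$ is hyperbolic with undistorted Magnus subgroups, and all the assertions follow. They are also clear for free groups.

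Otherwise apply (T2) to null words of length at most $n$, with every letter as a syllable. This gives $\lambda(\delta_G(n))=O(n)$. Since $\lambda(\operatorname{tow}(k))=2^k$, we get $\delta_G(n)\le\operatorname{tow}(\lfloor\log_2n\rfloor+C)$ for some integer $C$. The right side equals $\operatorname{tow}(\lfloor\log_2(2^Cn)\rfloor)$, so $\delta_G\preceq\delta_{BG}$ by [Pl].

Magnus subgroups and cyclic subgroups are good. If an element $\beta$ of such a subgroup has length at most $n$ in $G$, then Proposition 3.2(2) gives $\lambda(|\beta|)=O(n)$. This is the distortion bound. ∎
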